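\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{conj}{Conjecture}
\newcommand{\prf}{\noindent\textit{Proof}}
\newcommand{\cqfd}{\hfill$\square$\medskip}
\newcommand{\XD}{X\backslash D}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\scal}{\mathbf{s}}
\newcommand{\sbar}{\overline{\mathbf{s}}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\lich}{\mathbb{L}}
\newcommand{\eps}{\varepsilon}
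\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\DF}{DF}

\title{\textbf{Metrics of Poincaré type with constant scalar curvature: K-stability and coercivity}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $D$ be a simple normal crossing divisor in a compact Kähler manifold $X$, and suppose that $\XD$ carries a Poincaré type metric with constant scalar curvature. We prove that this metric is unique in its class up to automorphisms of $(X,D)$ and that, in the polarized case, the triple $(X,D,L)$ is K-polystable, as G.~Székelyhidi conjectured. When $D$ is smooth, we show moreover that the logarithmic K-energy is coercive modulo automorphisms, and we extend this to extremal metrics. An explicit threefold shows that the other implication in Székelyhidi's conjecture is false.
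\end{abstract}

\section{Introduction}

On a compact Kähler manifold, the consequences of the existence of a constant scalar curvature Kähler (cscK) metric are well understood. The metric is unique up to automorphisms \cite{bb}, the K-energy is coercive, and in the projective case the polarization is K-polystable \cite{dr,bdl2}. Conversely, coercivity implies existence \cite{cc}, and so does uniform K-stability \cite{tru}. This note establishes the necessary conditions for metrics with cusp singularities along a divisor.

We first fix the terminology, following \cite{auv1,auv2}. Let $D=\sum_{j=1}^ND_j$ be a simple normal crossing divisor in a compact Kähler manifold $(X,\omega_0)$ of dimension $m\geq2$. Let $\sigma_j$ be a section defining $D_j$, with $|\sigma_j|\leq1$ for a smooth hermitian metric. We write $dd^c=i\partial\overline\partial$ and set
\[
u_j=\log\big(\lambda-\log|\sigma_j|^2\big),\qquad \uu=\sum_ju_j\geq 1,\qquad \omega=\omega_0-dd^c\uu .
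\]
For $\lambda$ large, $\omega$ is a complete Kähler metric of finite volume on $\XD$. Let $\cW$ be the space of smooth real functions $w$ on $\XD$ for which all the norms
\[
|w|_k:=\sup_{\XD}\Big(\frac{|w|}{\uu}+\sum_{i=1}^k|\nabla^i_\omega w|_\omega\Big)
\]
are finite. Let $\cP$ be the set of $f\in\cW$ such that $\omega_f:=\omega_0+dd^cf$ is quasi-isometric to $\omega$. These $\omega_f$ are the \textit{metrics of Poincaré type} in the class $[\omega_0]$. The scalar curvature $\scal_f$ is for us the trace of the Ricci form, and its mean value is
\[
\sbar=-2\pi m\,\frac{c_1(K_X+D)[\omega_0]^{m-1}}{[\omega_0]^m}.
\]
The corresponding number for $D_j$ is denoted by $\sbar_{D_j}$. The conjecture of Székelyhidi \cite{sze}, in the form recalled in \cite{aas}, reads as follows.

\begin{conj}[Székelyhidi]\label{conj}
Let $D$ be smooth and $L$ ample. There is a cscK metric of Poincaré type in $2\pi c_1(L)$ if, and only if, $(X,D,L)$ is K-polystable and $\sbar<\sbar_D$.
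\end{conj}

H.~Auvray proved in \cite{auv2} that the inequalities $\sbar<\sbar_{D_j}$ are necessary. He then showed that the $D_j$ inherit cscK metrics \cite{auv3}, and obtained Futaki type obstructions \cite{auv4}. Less was known about stability itself. The toric case is studied in \cite{aas}. T.~Aoi \cite{aoi} obtained K-\textit{semi}stability when $D\in|L|$ is smooth and neither $D$ nor $(X,D)$ has holomorphic vector fields. Uniqueness was proved by Auvray \cite{auv1} when $K_X+D$ is ample, and by Y.~Xu and K.~Zheng \cite{xu,xz} for smooth $D$, under assumptions on automorphisms. X.~Xiao \cite{xiao} proved convexity of the logarithmic K-energy on the finite energy space, and included its coercivity in a conjectural criterion for existence.

Denote by $\cH$ the space of smooth Kähler potentials on $X$, by $\cM$ the logarithmic K-energy with cone angle zero, and by $J$ Aubin's functional (see part \ref{part_link}). Let $\Aut_0(X,D)$ be the identity component of the group of automorphisms preserving $D$. Our main result is:

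\begin{thm}\label{thm_main}
Let $D$ have simple normal crossings, and let $\varpi$ be a cscK metric of Poincaré type in $[\omega_0]$.
\begin{enumerate}
\item If $[\omega_0]=2\pi c_1(L)$, then $(X,D,L)$ is K-polystable.
\item Every cscK metric of Poincaré type in $[\omega_0]$ is of the form $g^*\varpi$ with $g\in\Aut_0(X,D)$.
\item If $D$ is smooth, there are $\delta,C>0$ such that
\[
\cM(\varphi)\geq\delta\inf_{g\in\Aut_0(X,D)}J(g\cdot\varphi)-C\qquad\text{for all }\varphi\in\cH .
\]
In the polarized case, $(X,D,L)$ is then uniformly K-stable whenever $\Aut_0(X,D)$ is trivial.
\end{enumerate}
\end{thm}

Together with \cite{auv2}, this proves the ``only if'' half of Conjecture \ref{conj}, and does so for normal crossings. The other half fails:

\begin{thm}\label{thm_ex}
There is a polarized threefold $(X,L)$ with a smooth connected divisor $D$ such that $(X,D,L)$ is uniformly K-stable and $\sbar<\sbar_D$, while $\XD$ carries no cscK metric of Poincaré type, in any Kähler class of $X$.
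\end{thm}

That conditions on $D$ should be added to the conjecture was suggested in \cite{auv3}, and supported in \cite{aas} by toric examples in the extremal case. Theorem \ref{thm_ex} confirms this for constant scalar curvature, with stability tested against all test configurations. Two questions are left open. We do not prove point 3 when components of $D$ meet. Nor do we decide whether coercivity, together with a cscK metric on $D$, suffices for existence.

Let us comment on the method. The compact proof of coercivity uses the regularity of weak minimizers and the compactness of sets of bounded entropy. The first is not available here, and the second fails because energy can escape into the cusp. We use instead the slope inequality of X.X.~Chen and Berman--Berndtsson \cite{bb}, and \textit{vary its base point}. This shows that the initial velocity of a geodesic along which $\cM$ grows slowly almost solves the Lichnerowicz equation. A barrier then prevents any loss at infinity. In the toric setting, Chen--Li--Sheng \cite{cls} had derived uniform stability from a perturbation of the metric.

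Part \ref{part_link} defines the stability notions and proves Theorem \ref{thm_ex}. Part \ref{part_geod} studies geodesics issuing from a metric of Poincaré type. In part \ref{part_prop} we state two key propositions, deduce Theorem \ref{thm_main}, and then prove them. Part \ref{part_gen} treats extremal metrics.

\section{Links with Székelyhidi's conjecture}\label{part_link}

\subsection{The logarithmic K-energy}

All integrals are divided by $[\omega_0]^m$. For a closed $(1,1)$-form $\alpha$, set
\[
E(\varphi)=\frac1{m+1}\sum_{i=0}^m\int\varphi\,\omega_\varphi^i\wedge\omega_0^{m-i},\qquad
E_\alpha(\varphi)=\sum_{i=0}^{m-1}\int\varphi\,\alpha\wedge\omega_\varphi^i\wedge\omega_0^{m-1-i},
\]
and $J(\varphi)=\int\varphi\,\omega_0^m-E(\varphi)$. For $g\in\Aut_0(X,D)$, we let $g\cdot\varphi$ be the potential of $g^*\omega_\varphi$ on which $E$ vanishes. We use the following facts about the finite energy spaces $(\cE^p,d_p)$, $p=1,2$; see \cite{dar,bbegz,bdl1,dr}.

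\begin{itemize}
\item[(P1)] Two points of $\cE^p$ are joined by a constant speed geodesic $(\Phi_t)$, the upper envelope of the subgeodesics lying below the end points. It is convex in $t$, and it is the only subgeodesic with these end points along which $E$ is affine. The $d_1$-distance between two geodesics is convex in $t$.
\item[(P2)] For $a,b\in\cE^p$,
\[
\int(a-b)_+^p\,\omega_a^m+\int(b-a)_+^p\,\omega_b^m\leq d_p(a,b)^p\leq\int(a-b)_+^p\,\omega_b^m+\int(b-a)_+^p\,\omega_a^m .
\]
This combines Darvas's Pythagorean formula, his estimates for ordered potentials, and the bound $\omega_P^m\leq\mathbf 1_{\{P=a\}}\omega_a^m+\mathbf 1_{\{P=b\}}\omega_b^m$ for the envelope $P$ of $\min(a,b)$ \cite{ddl}.
\item[(P3)] The integrals $\int\psi_0\,\omega_{\psi_1}\wedge\dots\wedge\omega_{\psi_m}$ are finite and $d_1$-continuous on $\cE^1$, and integration by parts is valid. The functional $E$ is concave and $1$-Lipschitz.
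\item[(P4)] On $\{E=0\}$, automorphisms act by isometries, $\sup\varphi\leq J(\varphi)+C$, and $C^{-1}J-C\leq d_1(0,\cdot)\leq CJ+C$.
\end{itemize}

Let $f\in\cP$. It has full mass and all powers of $\uu$ are integrable, so $f\in\cE^2$. For small $c>0$, the function $f+c\uu$ is quasi-plurisubharmonic and is $O(\uu)$, so it extends across $D$ and is bounded above. Hence $f\to-\infty$ along $D$. Every $w\in\cW$ is a multiple of a difference of two elements of $\cP$, so (P3) applies to $w$ as well.

Put $|\sigma|^2=\prod|\sigma_j|^2$ and $G_f=\log(|\sigma|^2\omega_f^m/\omega_0^m)$. Then $G_f\in\cW$ and $G_f=-2\uu+O(1)$. On $\XD$ we have $\Ric(\omega_f)=\theta-dd^cG_f$, where $\theta$ is a smooth form on $X$, independent of $f$, in the class $-2\pi c_1(K_X+D)$. The \textit{logarithmic K-energy} of $\psi\in\cE^1$ is
\begin{equation}\label{eq_M}
\cM(\psi)=\Ent(\omega_\psi^m|\omega_f^m)+\cN_f(\psi),\qquad
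\cN_f(\psi)=\int G_f\,\omega_\psi^m+\sbar E(\psi)-E_\theta(\psi),
\end{equation}
where $\Ent\geq0$ is the relative entropy. It does not depend on $f$ and is unchanged when a constant is added to $\psi$. Since $\cN_f$ is $d_1$-continuous, $\cM$ is lower semicontinuous. For bounded $\varphi$, the Poincaré--Lelong formula relates it to the usual K-energy $\cM_X$:
\begin{equation}\label{eq_MX}
\cM(\varphi)=\cM_X(\varphi)+2\pi\sum_{i=0}^{m-1}\int_D\varphi\,\omega_\varphi^i\wedge\omega_0^{m-1-i}+c_1E(\varphi)+c_2,
\end{equation}
with constants $c_1,c_2$. This has two consequences.

First, $\cM$ is convex along geodesics with end points in $\cH$. Indeed $\cM_X$ is convex by \cite{bb}, and the second term is the Monge--Ampère energy of a subgeodesic on the $D_j$.

Second, the differential of $\cM$ on $\cH$ is $\Aut_0(X,D)$-invariant. So $\cM(g\cdot\varphi)-\cM(\varphi)$ is independent of $\varphi$ and additive in $g$. In particular, \textit{if $\cM$ is bounded below on $\cH$, it is $\Aut_0(X,D)$-invariant}.

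\subsection{K-stability of a triple}

Assume $[\omega_0]=2\pi c_1(L)$. Let $(\cX,\cL)$ be a normal ample test configuration for $(X,L)$, compactified over $\mathbb P^1$, and let $\mathcal D$ be the closure of $D\times\C^*$. Up to a positive factor, Székelyhidi's Futaki invariant is
\[
\DF=\frac1{L^m}\Big((K_{\cX/\mathbb P^1}+\mathcal D)\cdot\cL^m+\frac{\sbar}{m+1}\,\cL^{m+1}\Big),
\]
see \cite{bhj1}. The triple is \textit{K-polystable} if $\DF\geq0$ always holds, with equality only when $(\cX,\mathcal D)$ is the product configuration of a $\C^*$-action on $(X,D)$. It is \textit{uniformly K-stable} if $\DF\geq\delta J^{\rm NA}$ for a fixed $\delta>0$. Here the non-Archimedean functional $J^{\rm NA}$ is positive on non-trivial configurations.

Let $\tau$ be the coordinate on the base. A smooth, positively curved, circle invariant metric on $\cL$ gives a path $\varphi_s\in\cH$, where $|\tau|^2=e^{-s}$, with $|\varphi_s|\leq C(1+s)$. The slope formulas of \cite{bhj2}, applied to each term of \eqref{eq_MX}, give
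\begin{equation}\label{eq_slope}
\lim_{s\to\infty}\frac{\cM(\varphi_s)}s=\DF-\frac{(\cX_0-\cX_0^{\rm red})\cdot\cL^m}{L^m}\leq\DF,\qquad
\lim_{s\to\infty}\frac{J(\varphi_s)}s=J^{\rm NA}.
\end{equation}
Hence an inequality $\cM\geq\delta J-C$ implies uniform K-stability. Moreover, from each point of $\cH$ there issues a geodesic ray $(\Psi_s)$ with $\Psi_s-\varphi_s$ uniformly bounded \cite{ber}.

\subsection{A stable triple without cscK metric}

We shall use the following result of Auvray, here and in the proof of coercivity.

\begin{thm}[\cite{auv3}]\label{thm_auv}
Let $D$ be smooth and let $\varpi$ be an extremal metric of Poincaré type. For each $j$ there are $a_j,\eta>0$ and a Kähler metric $\omega_j$ on $D_j$ such that, in coordinates where $D_j=\{z_1=0\}$,
\[
\varpi=\frac{a_j\,i\,dz_1\wedge d\overline{z_1}}{|z_1|^2\log^2|z_1|^2}+\omega_j+O\big(|\log|z_1||^{-\eta}\big)
\]
at every order. If $\varpi$ is cscK, so is $\omega_j$.
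\end{thm}

The next criterion is of the same type as those known in the compact case, see e.g.\ \cite{der}.

\begin{lem}\label{lem_crit}
Suppose that $B=L-(K_X+D)$ is base point free and that $b:=mB\cdot L^{m-1}/L^m<1/m$. Then $\cM\geq\delta J-C$ on $\cH$ for some $\delta,C>0$.
\end{lem}

\prf. Normalize $\sup\varphi=0$, so that $E(\varphi)\geq-J(\varphi)-C$. Put
\[
Q=E(\varphi)-\int\varphi\,\omega_\varphi^m=E_{\omega_0}(\varphi)-mE(\varphi).
\]
This is Aubin's functional $I-J$, so $Q\geq J(\varphi)/m$. Pick $\beta\geq0$ in $2\pi c_1(B)$. Then $[\theta]=[\beta]-[\omega_0]$, $\sbar=b-m$ and $E_\beta(\varphi)\leq0$. Thus \eqref{eq_M} gives
\[
\cM(\varphi)\geq-2\int\uu\,\omega_\varphi^m+Q-bJ(\varphi)-C .
\]
For any $A>0$, increasing $\lambda$ produces $\psi\in\cP$ with $\psi=-A\uu+O(1)$. By concavity, $E(\psi)-E(\varphi)\leq\int(\psi-\varphi)\omega_\varphi^m$, whence $A\int\uu\,\omega_\varphi^m\leq Q+C_A$. It remains to choose $A$ with $1-2/A>mb$. \cqfd

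\prf\ \textit{of Theorem \ref{thm_ex}.} Let $X$ be the blow-up of a line in the Fermat threefold of degree $30$ in $\mathbb P^4$. Let $D$ be the exceptional divisor and $H$ the hyperplane class. The normal bundle of the line has degree $-27$, which is odd. So $D$ is a Hirzebruch surface $\mathbb F_n$ with $n\geq1$. Its automorphism group is not reductive, so it has no cscK metric, by the Matsushima--Lichnerowicz theorem. By Theorem \ref{thm_auv}, $\XD$ has no cscK metric of Poincaré type.

The class $P=H-D$ is base point free, and $(H,P)$ embeds $X$ in $\mathbb P^4\times\mathbb P^2$. So $L=27H+P$ is ample. Since $K_X+D=25H+2D$, we get $B=3P$. From $H\cdot L^2>P\cdot L^2$ we get $L^3>28\,P\cdot L^2$, that is $b<9/28<1/3$. Lemma \ref{lem_crit} and \eqref{eq_slope} give uniform K-stability. Finally $\sbar=b-3<0$, whereas $\sbar_D>0$ because $-K_D$ is effective and non-zero. \cqfd

\section{Geodesics issuing from a metric of Poincaré type}\label{part_geod}

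No curvature assumption is made in this part.

\subsection{Initial velocities}

\begin{lem}\label{lem_approx}
Each $f\in\cP$ is the decreasing limit of a sequence $f_k\in\cH$ with $\cM(f_k)\to\cM(f)$.
\end{lem}

\prf. Let $\chi$ be smooth and convex, constant near $-\infty$, with $\chi(x)=x$ for $x\geq1$. Set $f_k=\chi(f+k)-k$. This function is constant near $D$, and
\[
0<\omega_{f_k}=\chi'\omega_f+(1-\chi')\omega_0+\chi''\,i\partial f\wedge\overline\partial f\leq C\omega_f .
\]
The densities $\omega_{f_k}^m/\omega_f^m$ are uniformly bounded, and equal to $1$ on $\{f>1-k\}$. So the entropy in \eqref{eq_M} tends to $0$, while $\cN_f(f_k)\to\cN_f(f)$. \cqfd

Let $f\in\cP$ and $\varphi\in\cH$, and let $(\Phi_t)_{t\in[0,1]}$ be the geodesic from $f$ to $\varphi$. For a constant $C_0\geq\sup(f-\varphi)$ we have $f-C_0t\leq\Phi_t\leq(1-t)f+t\varphi$. Hence, as $t\downarrow0$, the quotients $q_t=(\Phi_t-f)/t$ decrease on $\XD$ to a function $v_f=v_f(\varphi)$, and
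\begin{equation}\label{eq_bounds}
-C_0\leq v_f\leq q_t\leq\varphi-f .
\end{equation}
The following formulas are classical for smooth $f$; compare also \cite{dl,xz,xiao}.

\begin{prop}\label{prop_slope}
We have $\omega_{\Phi_t}^m\to\omega_f^m$ in total variation as $t\to0$, and
\begin{gather}
\int v_f\,\omega_f^m=E(\varphi)-E(f),\qquad\int|v_f|^p\,\omega_f^m=d_p(f,\varphi)^p\quad(p=1,2),\label{eq_mass}\\
\cM(\varphi)-\cM(f)\geq\int(\sbar-\scal_f)\,v_f\,\omega_f^m.\label{eq_sub}
\end{gather}
\end{prop}

\prf. Apply convexity to the geodesics from $f_k$ to $\varphi$ and let $k\to\infty$. By Lemma \ref{lem_approx} and lower semicontinuity,
\begin{equation}\label{eq_conv}
\cM(\Phi_t)\leq(1-t)\cM(f)+t\cM(\varphi).
\end{equation}
Since $\cN_f(\Phi_t)\to\cN_f(f)=\cM(f)$, it follows that $\Ent(\omega_{\Phi_t}^m|\omega_f^m)\to0$. Pinsker's inequality gives the first claim.

The concavity of $E$ and (P2) yield
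\begin{gather*}
\int q_t\,\omega_{\Phi_t}^m\leq E(\varphi)-E(f)\leq\int q_t\,\omega_f^m,\\
\int(q_t)_+^p\omega_{\Phi_t}^m+\int(q_t)_-^p\omega_f^m\leq d_p(f,\varphi)^p\leq\int(q_t)_+^p\omega_f^m+\int(q_t)_-^p\omega_{\Phi_t}^m .
\end{gather*}
Let $t\to0$. On the right we use \eqref{eq_bounds}, dominated convergence and the first claim. On the left we do the same after replacing $q_t$ by $\min(q_t,A)$, and then let $A\to\infty$. This proves \eqref{eq_mass}.

For $\psi\in\cE^1$, integration by parts gives
\[
\cN_f(\psi)-\cN_f(f)=\sbar\big(E(\psi)-E(f)\big)-\sum_{i=0}^{m-1}\int(\psi-f)\Ric(\omega_f)\wedge\omega_\psi^i\wedge\omega_f^{m-1-i}.
\]
Choose $A>0$ with $\alpha=\Ric(\omega_f)+A\omega_f\geq0$. The integrals $\int(\psi-f)\,\alpha\wedge\omega_\psi^i\wedge\omega_f^{m-1-i}$ are non-increasing in $i$, and so are the integrals $\int(\psi-f)\,\omega_\psi^i\wedge\omega_f^{m-i}$. Therefore
\begin{equation}\label{eq_N}
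\cN_f(\psi)-\cN_f(f)\geq(\sbar+Am)\big(E(\psi)-E(f)\big)-\int(\psi-f)(\scal_f+Am)\,\omega_f^m .
\end{equation}
Take $\psi=\Phi_t$. By \eqref{eq_conv} and the positivity of entropy, the left side is at most $t(\cM(\varphi)-\cM(f))$. Divide by $t$, let $t\to0$ and use \eqref{eq_mass} to get \eqref{eq_sub}. \cqfd

The next lemma is what allows us to move the base point. Its constants do not depend on $\varphi$.

\begin{lem}\label{lem_lip}
Given $f\in\cP$, there are $c,C>0$ with the following property. For all $\varphi\in\cH$ and all $w\in\cW$ with $|w|_2\leq c$, we have $f+w\in\cP$ and
\[
\int|v_{f+w}-v_f|\,\omega_f^m\leq C|w|_2\big(1+d_1(f,\varphi)\big).
\]
\end{lem}

\prf. Choose $c$ so that $|w|_2\leq c$ implies $\frac12\omega_f\leq\omega_{f+w}\leq2\omega_f$. Write $w=\eps w_1$ with $|w_1|_2=c$ and $0<\eps\leq1$. For $x\in[0,1]$ put $f_x=f+xw_1$ and $v_x=v_{f_x}$. Put also $R'=1+d_1(f,\varphi)$. By (P2), $d_1(f,f_x)\leq Cx$. By \eqref{eq_mass} we then have $\int|v_x|\omega_f^m\leq CR'$, and
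\[
\int(v_\eps-v_0)\,\omega_f^m=E(f)-E(f_\eps)+\int v_\eps(\omega_f^m-\omega_{f_\eps}^m)=O(\eps R').
\]
The convex combination, with weights $1-\eps$ and $\eps$, of the geodesics from $f_0$ and from $f_1$ to $\varphi$ is a subgeodesic from $f_\eps$ to $\varphi$. Hence
\[
r:=v_\eps-v_0-\eps(v_1-v_0)\geq0 .
\]
We have just seen that $\int r\,\omega_f^m=O(\eps R')$. As $r\geq0$, this bounds its $L^1$ norm, and hence that of $v_\eps-v_0$. \cqfd

\subsection{Holomorphic gradients}

Fix $f\in\cP$ with $E(f)=0$, and write $\varpi=\omega_f$. From now on, $L^p$ norms refer to $\varpi^m$. For a function $h$, let $\xi_h$ be half its Riemannian gradient, so that the Lie derivative of $\varpi$ along $\xi_h$ is $dd^ch$. Let $\kk$ be the space of $h\in\cW$ such that $\xi_h$ is real holomorphic, and let $\kk_0$ be the subspace of functions of mean zero. The first half of the next lemma goes back to \cite{auv1,auv4}.

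\begin{lem}\label{lem_hol}
If $h$ is smooth and $\xi_h$ is holomorphic and $L^2$, then $\xi_h$ extends to $X$, is tangent to $D$, and has a smooth complex potential on $X$. Moreover $h$ is bounded and lies in $\kk$. The elements of $\Aut_0(X,D)$ preserving $\varpi$ form a relatively compact subgroup.
\end{lem}

\prf. Where $D=\{z_1\cdots z_k=0\}$, write $\xi_h^{1,0}$ in the frame $z_1\partial_1,\dots,z_k\partial_k,\partial_{k+1},\dots,\partial_m$. The coefficients are holomorphic off $D$ and square integrable for Lebesgue measure, so they extend. Thus $\xi_h$ and its derivatives are bounded for $\omega$, and $h\in\cW$. The function $h-2\xi_h^{1,0}(f)$ is $O(\uu)$, and its $\overline\partial$ is a constant multiple of the smooth form $\iota_{\xi_h^{1,0}}\omega_0$. It therefore extends smoothly to $X$, and $h$ is bounded.

If $g^*\varpi=\varpi$, then $g^*\omega_0\leq C\varpi$. In a chart as above, fix a vector $e$ with no vanishing coordinate. The $\varpi$-area of the disc $\{z+\zeta e:|\zeta|<r\}$ is $O(1/|\log r|)$, uniformly in $z$. The mean value inequality for holomorphic curves of small area \cite[\S4.3]{ms} then bounds $|dg_z(e)|_{\omega_0}$ independently of $g$ and $z$. Such vectors $e$ span $\C^m$, so the subgroup is equicontinuous on $X$. \cqfd

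Thus $\kk$ is a finite-dimensional Lie algebra for the Poisson bracket, and the $L^2$ product on it is invariant. Let $G\subset\Aut_0(X,D)$ be the connected group generated by the fields $\xi_h$ and the Killing fields $i\xi_h$, for $h\in\kk$. By the Cartan decomposition, each element of $G$ is the product of an isometry of $\varpi$ and of some $\exp\xi_h$.

For $h\in\kk_0$, let $\gamma_t$ be the flow of $\xi_h$ and set $F^h_t=f+\int_0^t\gamma_s^*h\,ds$. Then $F_t^h=\gamma_t\cdot f$. This path solves the geodesic equation on $\XD$ and $E$ vanishes along it, so it is a geodesic in the sense of (P1). Letting $t\to0$ in (P2) gives its speed. Hence
\begin{equation}\label{eq_orbit}
G\cdot f=\{F_1^h:h\in\kk_0\},\qquad F_t^h=F_1^{th},\qquad d_p(f,F_1^h)=\|h\|_{L^p}.
\end{equation}
Call $\varphi\in\cH$ \textit{centred} if $E(\varphi)=0$ and $d_2(f,\varphi)\leq d_2(f,g\cdot\varphi)$ for all $g\in G$.

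\begin{lem}\label{lem_centre}
Every $G$-orbit in $\cH\cap\{E=0\}$ contains a centred potential. If $\varphi$ is centred, then $v_f(\varphi)$ is $L^2$-orthogonal to $\kk$.
\end{lem}

\prf. The first claim holds because $h\mapsto d_2(F_1^h,\varphi)$ is continuous and proper on $\kk_0$, by \eqref{eq_orbit}.

Let $\varphi$ be centred, $v=v_f(\varphi)$ and $h\in\kk_0$. Then
\[
\|v\|_{L^2}=d_2(f,\varphi)\leq d_2(F_t^h,\varphi)\leq d_2(F_t^h,\Phi_t)+(1-t)\|v\|_{L^2}.
\]
The functions $(\Phi_t-F_t^h)/t$ tend to $v-h$ and lie between $-C$ and $C\uu$. As in the proof of \eqref{eq_mass}, the upper bound in (P2) gives $\limsup_{t\to0}d_2(F_t^h,\Phi_t)/t\leq\|v-h\|_{L^2}$. So $\|v\|_{L^2}\leq\|v-h\|_{L^2}$ for all $h\in\kk_0$, that is $v\perp\kk_0$. Finally $v$ has mean zero by \eqref{eq_mass}. \cqfd

\section{The key propositions}\label{part_prop}

\subsection{Statements, and proof of Theorem \ref{thm_main}}

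We now assume that $\varpi=\omega_f$ is cscK, with $E(f)=0$. Let $\Delta=\operatorname{tr}_\varpi dd^c$, and let
\[
\lich w=\Delta^2w+\langle\Ric(\varpi),dd^cw\rangle
\]
be the Lichnerowicz operator. It is the opposite of the linearized scalar curvature, and it equals $\mathfrak D^*\mathfrak D$, where $\mathfrak D=\overline\partial\nabla^{1,0}$.

\begin{prop}\label{prop_key1}
We have $\cM\geq\cM(f)$ on $\cH\cup\cP$. Moreover, there are $c,C>0$ such that for all $\varphi\in\cH$ and all $w\in\cW$ with $|w|_2\leq c$,
\[
\Big|\int v_f(\varphi)\,\lich w\;\varpi^m\Big|\leq\cM(\varphi)-\cM(f)+C\big(1+d_1(f,\varphi)\big)|w|_2|w|_4 .
\]
\end{prop}

\begin{prop}\label{prop_key2}
Let $\varphi_k\in\cH$ satisfy $E(\varphi_k)=0$, and put $R_k=d_1(f,\varphi_k)$. Assume that
\begin{enumerate}
\item[(a)] $\inf_kR_k>0$ and $\cM(\varphi_k)-\cM(f)=o(R_k)$;
\item[(b)] either $D$ is smooth, or $d_2(f,\varphi_k)=O(R_k)$.
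\end{enumerate}
Then a subsequence of $V_k=v_f(\varphi_k)/R_k$ converges in $L^1$ to an element of $\kk$.
\end{prop}

We defer the proofs to section \ref{section_prfs} and first derive the theorem.

\medskip
\prf\ \textit{of Theorem \ref{thm_main}.} By Proposition \ref{prop_key1}, $\cM$ is bounded below on $\cH$, hence $G$-invariant. All three points rest on the following statement:
\begin{center}
$(*)$\quad\textit{no sequence of centred potentials satisfies (a) and (b).}
\end{center}
Indeed, the limit of the $V_k$ would lie in $\kk$ and have $L^1$ norm $1$, by \eqref{eq_mass}. But the elements of $\kk$ are bounded, so this limit would also be orthogonal to $\kk$, by Lemma \ref{lem_centre}.

\medskip
\textit{Point 3.} By $(*)$, there is $\delta>0$ such that $\cM(\varphi)-\cM(f)\geq\delta\,d_1(f,\varphi)$ for every centred $\varphi$ with $d_1(f,\varphi)\geq1$. Hence $\cM(\varphi)\geq\cM(f)+\delta(d_1(f,\varphi)-1)$ for every centred $\varphi$. We conclude by Lemma \ref{lem_centre}, (P4) and \eqref{eq_slope}.

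\medskip
\textit{Point 2.} Let $f'\in\cP$ be another cscK potential, with $E(f')=0$. Both $f$ and $f'$ minimize $\cM$ on $\cP$. By Lemma \ref{lem_approx} there are $\varphi_k\in\cH$ with $E(\varphi_k)=0$, $\varphi_k\to f'$ in $d_2$, and $\cM(\varphi_k)\to\cM(f)$. Their centred translates $g_k\cdot\varphi_k$ stay at bounded $d_2$-distance from $f$. So $(*)$ forces $d_1(f,g_k\cdot\varphi_k)\to0$. Thus $f'$ lies in the $d_1$-closure of $G\cdot f$, and this orbit is closed by \eqref{eq_orbit}.

\medskip
\textit{Point 1.} As $\cM$ is bounded below, \eqref{eq_slope} gives $\DF\geq0$. Suppose $\DF=0$. Then $\cX_0$ is reduced and $\cM(\varphi_s)=o(s)$. Write $\overline\psi=\psi-E(\psi)$ for any potential $\psi$. We have $d_2(f,\overline\varphi_s)=O(s)$, so by $(*)$ the centred translates of $\overline\varphi_s$ are at $d_1$-distance $o(s)$ from $f$. By \eqref{eq_orbit}, there are $h_s\in\kk_0$, bounded as $s\to\infty$, with
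\[
d_1(F_s^{h_s},\overline\varphi_s)=o(s).
\]
Let $h$ be a limit point of $(h_s)$, and $\gamma_t$ the flow of $\xi_h$. By Lemma \ref{lem_hol}, we can choose $\Psi_0\in\cH$ whose Kähler form is invariant under the flow of $i\xi_h$. Let $(\Psi_t)$ be the geodesic ray of the test configuration issuing from $\Psi_0$. By convexity of $d_1$, for $0\leq t\leq s$,
\[
d_1(F_t^{h_s},\overline\Psi_t)\leq d_1(f,\overline\Psi_0)+\tfrac ts\,o(s).
\]
Letting $s\to\infty$, we see that $d_1(F_t^h,\overline\Psi_t)$ is bounded. By the choice of $\Psi_0$, the path $\gamma_t\cdot\overline\Psi_0$ is a smooth geodesic ray, and it stays at constant distance from $F_t^h$. The function $d_1(\gamma_t\cdot\overline\Psi_0,\overline\Psi_t)$ is therefore convex, bounded, and zero at $t=0$. So it vanishes identically.

We finish as in \cite{ber,bdl2}. For a suitable lift of $\xi_h$ to $L$, the hermitian metric defined by $\Psi_t$ is the pull-back under the flow of the one defined by $\Psi_0$. The lift acts on $H^0(X,L^k)$ with real eigenvalues. For a section $\varsigma\neq0$, the quantity $\sup_X|\varsigma|^2_{k\Psi_t}$ is then comparable to $e^{-\mu t}$, where, with the appropriate sign convention, $\mu$ is the least eigenvalue occurring in $\varsigma$. On the other hand, $\Psi_t-\varphi_t$ is bounded and $\cX_0$ is reduced. So, for $k$ sufficiently divisible, $\mu$ is also the largest integer such that $\tau^{-\mu}\varsigma$ extends holomorphically to $\cX$ near $\cX_0$. The eigenvalues are thus integers, and $\xi_h$ generates a $\C^*$-action preserving $D$. Its weight filtration is the filtration of $(\cX,\cL)$. An ample test configuration is determined by its filtration \cite{bhj1}, so $(\cX,\mathcal D)$ is the product configuration of this action. \cqfd

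\begin{rmk}
For smooth $D$, consider the deformation to the normal cone of $D_j$ with parameter $c$. As $c\to0$, both $\DF$ and $J^{\rm NA}$ are $O(c^2)$, and their ratio tends to $\sbar_{D_j}-\sbar$. The constraint of \cite{auv2} is thus the infinitesimal form of uniform K-stability along one family of test configurations. This does not give an independent proof of it, since Theorem \ref{thm_auv} relies on \cite{auv2}.
\end{rmk}

\subsection{Proofs of Propositions \ref{prop_key1} and \ref{prop_key2}}\label{section_prfs}

\subsubsection{Proof of Proposition \ref{prop_key1}}

Inequality \eqref{eq_sub} gives $\cM\geq\cM(f)$ on $\cH$, and Lemma \ref{lem_approx} extends this to $\cP$. In particular $\cM(f+w)\geq\cM(f)$. Applying \eqref{eq_sub} at the base point $f+w$, we get
\begin{equation}\label{eq_moved}
\cM(\varphi)-\cM(f)\geq\int(\sbar-\scal_{f+w})\,v_{f+w}\,\omega_{f+w}^m .
\end{equation}
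Put $\alpha=dd^cw$. For $c$ small, the remainder $\sbar-\scal_{f+w}-\lich w$ is bounded pointwise by $C(|\alpha|^2+|\alpha||\nabla^2\alpha|+|\nabla\alpha|^2)$. Landau's inequality along the geodesics of the complete metric $\varpi$ gives $\sup|\nabla\alpha|^2\leq C\sup|\alpha|\sup|\nabla^2\alpha|$. So the remainder is $O(|w|_2|w|_4)$. We also have $|\lich w|\leq C|w|_4$ and $\omega_{f+w}^m=(1+O(|w|_2))\varpi^m$.

By Lemma \ref{lem_lip} and \eqref{eq_mass}, the right side of \eqref{eq_moved} therefore differs from $\int v_f\,\lich w\,\varpi^m$ by at most $C(1+d_1(f,\varphi))|w|_2|w|_4$. Apply this to $w$ and to $-w$. \cqfd

\subsubsection{Proof of Proposition \ref{prop_key2}}

We have $\|V_k\|_{L^1}=1$. By \eqref{eq_bounds} and (P4), $v_f(\varphi_k)\leq C(1+R_k)+C\uu$. So there is a constant $C_1$ with
\begin{equation}\label{eq_upper}
V_k\leq C_1\uu\qquad\text{for all }k.
\end{equation}
Fix $w\in\cW$, apply Proposition \ref{prop_key1} to $\eps w$ and divide by $\eps R_k$. Letting $k\to\infty$ and then $\eps\to0$, we obtain
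\begin{equation}\label{eq_weak}
\int V_k\,\lich w\;\varpi^m\longrightarrow0\qquad\text{for every }w\in\cW .
\end{equation}

\textit{Step 1: local compactness.} For $w\neq0$, apply Proposition \ref{prop_key1} to $c\,(|w|_2|w|_4)^{-1/2}w$. This gives, uniformly in $k$ and $w$,
\begin{equation}\label{eq_interp}
\Big|\int V_k\,\lich w\;\varpi^m\Big|\leq C\big(|w|_2|w|_4\big)^{1/2}.
\end{equation}
Let $U\Subset U'\Subset\XD$ be coordinate balls, and let $w\in C_c^\infty(U)$. Taking differences of mollifications by an even kernel at dyadic scales, we write $w=\sum_{n\geq0}w_n$ with $w_n\in C_c^\infty(U')$ and
\[
|w_n|_2\leq C2^{-3n/2}\|w\|_{C^{3,1/2}},\qquad|w_n|_4\leq C2^{n/2}\|w\|_{C^{3,1/2}}.
\]
Summing \eqref{eq_interp} over $n$ gives $|\int V_k\lich w\,\varpi^m|\leq C\|w\|_{C^{3,1/2}}$.

Let $p=8m$, with conjugate exponent $p'$. The embeddings $W_0^{4,p}(U)\subset C^{3,1/2}$ and $W_0^{1,p}(U)\subset C^0$ are compact. By duality, $(\lich V_k)$ is relatively compact in $W^{-4,p'}(U)$, and $(V_k)$ is relatively compact in $W^{-1,p'}(U)$. For $U''\Subset U$, apply the elliptic estimate
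\[
\|V\|_{L^{p'}(U'')}\leq C\big(\|\lich V\|_{W^{-4,p'}(U)}+\|V\|_{W^{-1,p'}(U)}\big)
\]
to the differences $V_k-V_l$. It shows that a subsequence converges in $L^1_{\rm loc}(\XD)$ to some $V$. By \eqref{eq_weak}, $\lich V=0$, so $V$ is smooth.

\medskip
\textit{Step 2: the convergence holds in $L^1$, and $V\in L^2$.} If $d_2(f,\varphi_k)=O(R_k)$, then $(V_k)$ is bounded in $L^2$ by \eqref{eq_mass}. Both claims follow, since the volume is finite.

Assume instead that $D$ is smooth. Fix $j$ and put $t=u_j$. For $S$ large we use the barrier
\[
w_S=\tfrac32\log\big(1+e^{2(t-S)/3}\big)\in\cW .
\]
Its derivative $\ell$ with respect to $t$ satisfies $\ell'=\frac23\ell(1-\ell)$ and $0<\ell\leq\min(1,e^{2(t-S)/3})$. In particular $|\lich w_S|\leq C\ell$ on $\XD$, with $C$ independent of $S$.

Consider the product metric of Theorem \ref{thm_auv}, and functions of $\log(-\log|z_1|^2)$; this variable equals $t+O(e^{-t})$ at every order. On such functions the Laplacian is $a_j^{-1}(\partial^2-\partial)$, and the Lichnerowicz operator is
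\[
a_j^{-2}\big((\partial^2-\partial)^2-2(\partial^2-\partial)\big)=a_j^{-2}(\partial^4-2\partial^3-\partial^2+2\partial).
\]
A direct computation gives
\[
\ell'''-2\ell''-\ell'+2\ell=\ell\Big(2+(1-\ell)\big(\tfrac{16}9\ell^2-\tfrac{34}{27}\big)\Big)\geq\tfrac{20}{27}\,\ell .
\]
By Theorem \ref{thm_auv}, passing to $\varpi$ causes an error $o(1)\ell$ as $t\to\infty$, uniformly in $S$. So there are $S_0$ and $c_0>0$, independent of $S$, such that $\lich w_S\geq c_0\ell$ on $\{t\geq S_0\}$. On $\{t\leq S_0\}$ we have $|\lich w_S|\leq Ce^{-2S/3}$.

The functions $W_k=C_1\uu-V_k$ are non-negative by \eqref{eq_upper}, and bounded in $L^1$. Since $\ell\geq\frac12$ on $\{t\geq S\}$, we get for $S\geq S_0$
\[
\frac{c_0}2\int_{\{t\geq S\}}W_k\,\varpi^m\leq C_1\int\uu\,\lich w_S\,\varpi^m-\int V_k\,\lich w_S\,\varpi^m+Ce^{-2S/3}.
\]
The volume of $\{t\geq S\}$ is $O(e^{-S})$, so $\uu\,e^{2t/3}$ is integrable. The first term on the right is therefore $O(e^{-2S/3})$. The second tends to $0$ by \eqref{eq_weak}. As $|V_k|\leq W_k+C_1\uu$, we conclude that
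\[
\limsup_{k\to\infty}\int_{\{t\geq S\}}|V_k|\,\varpi^m\leq Ce^{-2S/3}.
\]
This holds for every $j$. Hence $V_k\to V$ in $L^1$, and $V$ satisfies the same tail bound.

Near a point $x$ close to $D_j$, the metric $\varpi$ has bounded geometry in quasi-coordinates \cite{auv1}. These are local covers whose multiplicity is $O(e^{t(x)})$. The interior estimate for $\lich V=0$ gives
\[
|V(x)|\leq Ce^{t(x)}\int_{\{t\geq t(x)-1\}}|V|\,\varpi^m\leq Ce^{t(x)/3}.
\]
Thus $V\in L^2$.

\medskip
\textit{Step 3: $V\in\kk$.} Since $V\in L^2$ and $\lich V=0$, interior estimates in quasi-coordinates show that all derivatives of $V$ are in $L^2$. The metric is complete, so we may integrate by parts:
\[
\|\mathfrak DV\|_{L^2}^2=\int V\,\lich V\,\varpi^m=0 .
\]
So $\xi_V$ is holomorphic and $L^2$, and Lemma \ref{lem_hol} gives $V\in\kk$. \cqfd

\section{Generalization: the extremal case}\label{part_gen}

Let $\T$ be a maximal compact torus in the group of reduced automorphisms of $X$ that preserve $D$. Take $\omega_0$, the $|\sigma_j|$ and all potentials $\T$-invariant. Let $\varpi=\omega_f$ be a $\T$-invariant extremal metric of Poincaré type, so that $\xi:=\xi_{\scal_f}$ is holomorphic.

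In this part, $\kk$ denotes the space of \textit{invariant} $h\in\cW$ with holomorphic gradient. For such an $h$, Lemma \ref{lem_hol} shows that $\T$ and the flow of $i\xi_h$ lie in a common compact torus. By maximality, this flow lies in $\T$. So $\kk$ is the space of Hamiltonians of $\T$, it contains $\scal_f$, and $G=\T^\C$.

Let $h_\varphi=\scal_f+\xi(\varphi-f)$, the potential of $\xi$ for $\omega_\varphi$. Let $E^\xi$ be the primitive of the one-form $\psi\mapsto\int\psi\,h_\varphi\,\omega_\varphi^m$. The modified K-energy is $\cM^\xi=\cM-\sbar E+E^\xi$.

\begin{thm}\label{thm_ext}
If $D$ is smooth, there are $\delta,C>0$ such that, for all $\T$-invariant $\varphi\in\cH$,
\[
\cM^\xi(\varphi)\geq\delta\inf_{g\in\T^\C}J(g\cdot\varphi)-C .
\]
\end{thm}

This is the necessity, on smooth potentials, of the coercivity condition in the conjecture of \cite{xiao}.

\medskip
\prf. By \cite{bwn,ajl}, $E^\xi$ extends $d_1$-continuously to invariant potentials of finite energy and is affine along geodesics. Moreover, for $A$ large, $AE-E^\xi$ is the energy attached to a positive weight, so it lies below its tangents. Thus, for every invariant $f'\in\cP$,
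\[
E^\xi(\psi)-E^\xi(f')\geq A\big(E(\psi)-E(f')\big)-\int(\psi-f')(A-h_{f'})\,\omega_{f'}^m .
\]
Combining this with \eqref{eq_N} at $f'$, the proof of \eqref{eq_sub} gives
\[
\cM^\xi(\varphi)-\cM^\xi(f')\geq\int(h_{f'}-\scal_{f'})\,v_{f'}\,\omega_{f'}^m .
\]
In particular $f$ minimizes $\cM^\xi$. The differential of $\cM^\xi$ is $\T^\C$-invariant, so $\cM^\xi$ is $\T^\C$-invariant as well.

Now set $\lich w=\Delta^2w+\langle\Ric(\varpi),dd^cw\rangle+\xi(w)$. This operator is the real part of $\mathfrak D^*\mathfrak D$. It commutes with $\T$ and equals $\mathfrak D^*\mathfrak D$ on invariant functions. For invariant $w$,
\[
h_{f+w}-\scal_{f+w}=\lich w+O(|w|_2|w|_4).
\]
So Proposition \ref{prop_key1} holds for $\cM^\xi$ and invariant $w$. Since $v_f(\varphi)$ is invariant, averaging over $\T$ extends it to all $w\in\cW$.

In the proof of Proposition \ref{prop_key2}, only the barrier computation changes, through the extra term $\xi(w_S)=\ell\,\xi(u_j)$. This term is $O(e^{-t})\ell$ because $\xi$ is tangent to $D$, and Theorem \ref{thm_auv} covers extremal metrics. The limit $V$ is invariant, so it lies in $\kk$. Statement $(*)$ and the proof of point 3 of Theorem \ref{thm_main} then apply with $G=\T^\C$. \cqfd

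\begin{footnotesize}
\begin{thebibliography}{99}
\bibitem{aoi} T. Aoi, \textit{A conical approximation of constant scalar curvature Kähler metrics of Poincaré type}, arXiv:2210.11862.
\bibitem{aas} V. Apostolov, H. Auvray, L.M. Sektnan, \textit{Extremal Kähler Poincaré type metrics on toric varieties}, arXiv:1711.08424.
\bibitem{ajl} V. Apostolov, S. Jubert, A. Lahdili, \textit{Weighted K-stability and coercivity with applications to extremal Kähler and Sasaki manifolds}, Geom. Topol. 27 (2023).
\bibitem{auv1} H. Auvray, \textit{The space of Poincaré type Kähler metrics on the complement of a divisor}, arXiv:1109.3159.
\bibitem{auv2} H. Auvray, \textit{Metrics of Poincaré type with constant scalar curvature: a topological constraint}, arXiv:1110.4548.
\bibitem{auv3} H. Auvray, \textit{Asymptotic properties of extremal Kähler metrics of Poincaré type}, Proc. London Math. Soc. 115 (2017); arXiv:1401.0123.
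\bibitem{auv4} H. Auvray, \textit{Note on Poincaré type Kähler metrics and Futaki characters}, arXiv:1401.0128.
\bibitem{ber} R. Berman, \textit{K-polystability of $\mathbb Q$-Fano varieties admitting Kähler-Einstein metrics}, Invent. Math. 203 (2016).
\bibitem{bb} R. Berman, B. Berndtsson, \textit{Convexity of the K-energy on the space of Kähler metrics and uniqueness of extremal metrics}, J. Amer. Math. Soc. 30 (2017).
\bibitem{bbegz} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, \textit{Kähler-Einstein metrics and the Kähler-Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).
\bibitem{bdl1} R. Berman, T. Darvas, C.H. Lu, \textit{Convexity of the extended K-energy and the large time behavior of the weak Calabi flow}, Geom. Topol. 21 (2017).
\bibitem{bdl2} R. Berman, T. Darvas, C.H. Lu, \textit{Regularity of weak minimizers of the K-energy and applications to properness and K-stability}, Ann. Sci. Éc. Norm. Supér. 53 (2020).
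\bibitem{bwn} R. Berman, D. Witt Nyström, \textit{Complex optimal transport and the pluripotential theory of Kähler-Ricci solitons}, arXiv:1401.8264.
\bibitem{bhj1} S. Boucksom, T. Hisamoto, M. Jonsson, \textit{Uniform K-stability, Duistermaat-Heckman measures and singularities of pairs}, Ann. Inst. Fourier 67 (2017).
\bibitem{bhj2} S. Boucksom, T. Hisamoto, M. Jonsson, \textit{Uniform K-stability and asymptotics of energy functionals in Kähler geometry}, J. Eur. Math. Soc. 21 (2019).
\bibitem{cls} B. Chen, A.-M. Li, L. Sheng, \textit{Uniform K-stability for extremal metrics on toric varieties}, J. Differential Equations 257 (2014).
\bibitem{cc} X.X. Chen, J. Cheng, \textit{On the constant scalar curvature Kähler metrics (II)}, J. Amer. Math. Soc. 34 (2021).
\bibitem{dar} T. Darvas, \textit{The Mabuchi geometry of finite energy classes}, Adv. Math. 285 (2015).
\bibitem{ddl} T. Darvas, E. Di Nezza, C.H. Lu, \textit{Monotonicity of nonpluripolar products and complex Monge-Ampère equations with prescribed singularity}, Anal. PDE 11 (2018).
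\bibitem{dr} T. Darvas, Y. Rubinstein, \textit{Tian's properness conjectures and Finsler geometry of the space of Kähler metrics}, J. Amer. Math. Soc. 30 (2017).
\bibitem{der} R. Dervan, \textit{Alpha invariants and coercivity of the Mabuchi functional on Fano manifolds}, Ann. Fac. Sci. Toulouse Math. 25 (2016).
\bibitem{dl} E. Di Nezza, C.H. Lu, \textit{Geodesic distance and Monge-Ampère measures on contact sets}, Anal. Math. 48 (2022).
\bibitem{ms} D. McDuff, D. Salamon, \textit{J-holomorphic curves and symplectic topology}, AMS Colloquium Publications 52.
\bibitem{sze} G. Székelyhidi, \textit{Extremal metrics and K-stability}, PhD thesis, Imperial College, 2006.
\bibitem{tru} A. Trusiani, \textit{A solution to the Yau-Tian-Donaldson conjecture through special Fujita approximations}, arXiv:2605.30063.
\bibitem{xiao} X. Xiao, \textit{On weighted twisted K-energy and its applications}, arXiv:2602.20302.
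\bibitem{xu} Y. Xu, \textit{The uniqueness of Poincaré type constant scalar curvature Kähler metric}, preprint.
\bibitem{xz} Y. Xu, K. Zheng, \textit{The uniqueness of Poincaré type extremal Kähler metric}, preprint.
\end{thebibliography}
\end{footnotesize}

\end{document}
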